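\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref,geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\J}{\mathcal J}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\rk}{\operatorname{rank}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{\sc Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Hadamard Manifolds with Large Euclidean Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the ranks in which rank rigidity holds for Hadamard $d$-manifolds, $d\geq 5$, when nothing is assumed about their isometries. Manifolds of rank at least $d-2$ split off a Euclidean factor. In every rank $k$ with $2\leq k\leq d-3$ there are smooth examples that are neither reducible nor symmetric. For real-analytic metrics, rigidity holds whenever $k$ exceeds the Radon--Hurwitz number of $d-k$, and in particular in higher rank whenever $d-k$ is odd.
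\end{abstract}

\maketitle

\section{Introduction}

A \textit{Hadamard manifold} is a complete, simply connected Riemannian manifold with $\sec\leq 0$. The \textit{rank} of a geodesic in a Hadamard $d$-manifold $M$ is the dimension of the space of parallel Jacobi fields along it, the tangent field included. The rank $k$ of $M$ is the least rank of a complete geodesic, and $d-k$ is its \textit{corank}. The manifold has \textit{higher rank} if $k\geq 2$. This is the case when every geodesic lies in a \textit{flat}, that is, a totally geodesic copy of a Euclidean space, of dimension at least two.

Hadamard manifolds of higher rank are known to be reducible or symmetric when they have enough isometries. Ballmann \cite{ba} and Burns--Spatzier \cite{busp}, building on \cite{bbe,bbs}, proved this for universal covers of finite volume manifolds with bounded curvature. Eberlein and Heber \cite{ebhe} require only that the isometry group satisfy the duality condition, and Watkins \cite{wa} extended their theorem to manifolds without focal points. Heber \cite{he} treated homogeneous spaces. Stadler's rigidity theorems for CAT(0) spaces \cite{st} assume a periodic flat. With no hypothesis on isometries, Bettiol and Schmidt \cite{besc} proved rigidity in dimension three.

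Some neighboring rigidity statements are false. There are nonsymmetric, irreducible manifolds of higher rank with $\sec\geq0$ \cite{spst}, and nonsymmetric infinite volume manifolds of higher hyperbolic rank \cite{co,lisc}. To our knowledge, the corresponding question for Hadamard manifolds has remained open: \textit{is every irreducible Hadamard manifold of higher rank symmetric?} The answer is no, and for $d\geq5$ our first two theorems locate exactly where rigidity stops.

\begin{mainthm}\label{thm:A}
Let $2\leq k\leq d-3$. There is a smooth Hadamard $d$-manifold of rank $k$ and bounded curvature in which every geodesic lies in a $k$-flat, which has holonomy group $SO(d)$, and which is not symmetric.
\end{mainthm}

\begin{mainthm}\label{thm:B}
Let $M$ be a smooth Hadamard $d$-manifold with $d\geq5$ and rank at least $d-2$. Then $M$ is isometric to $M'\times\R^{d-4}$ for some Hadamard $4$-manifold $M'$. If the rank is at least $d-1$, then $M$ is the product of a surface and $\R^{d-2}$.
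\end{mainthm}

The metrics in Theorem \ref{thm:A} are not real-analytic, and in most ranks they cannot be. For $r=2^{4a+b}(2c+1)$ with $0\leq b\leq 3$, let $\rho(r)=8a+2^b$ be the Radon--Hurwitz number.

\begin{mainthm}\label{thm:C}
A real-analytic Hadamard $d$-manifold of rank $k$ with $\rho(d-k)<k<d$ is reducible or symmetric.
\end{mainthm}

Theorems \ref{thm:A} and \ref{thm:B} together give:

\begin{maincor}
Let $d\geq5$ and $2\leq k\leq d$. All smooth Hadamard $d$-manifolds of rank $k$ are reducible or symmetric if and only if $k\geq d-2$.
\end{maincor}

Since $\rho(r)=1$ for odd $r$, and $\rho(r)\leq 2\log_2r+2$ for all $r$, Theorem \ref{thm:C} gives:

\begin{maincor}
A real-analytic Hadamard $d$-manifold of higher rank is reducible or symmetric if its corank is odd, or if its rank exceeds $2\log_2d+2$.
\end{maincor}

In corank three, then, rigidity holds for analytic metrics and fails for smooth ones in every dimension $d\geq5$. Two cases are not decided here: rank two in dimension four, and analytic metrics with $2\leq k\leq\min\{\rho(d-k),d-3\}$.

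The proofs of Theorems \ref{thm:B} and \ref{thm:C} rest on an idea that Schmidt, Shankar, and Spatzier \cite{sss} applied to manifolds with $\sec\geq1$ and large spherical rank. The directions making extremal curvature with a vector $v$ form a distribution on each unit tangent sphere. This distribution is \textit{totally geodesic}, so projective geometry and topology constrain it. In \cite{sss} it has codimension one. There, any two of the resulting great subspheres meet, a theorem of Hangan and Lutz \cite{halu} makes the distribution algebraic and contact, and even dimensional spheres are excluded by parity.

In nonpositive curvature the distribution formed by parallel Jacobi fields is also integrable, and its leaves lie in the unit spheres of flats (Section \ref{sec:flats}). This rules out the contact alternative. It also gives intersections of leaves a global meaning, because a line common to two flats has both of them in its parallel set. In corank two, the leaves through a sufficiently curved point share a great subsphere, and this subsphere is tangent to a Euclidean factor (Section \ref{sec:three}). Manifolds with no such point are handled by studying the boundary of a parallel set (Section \ref{sec:two}).

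In higher corank, Adams' theorem \cite{ad} takes the place of parity and forces leaves to intersect. This use of vector fields on spheres goes back to Ferus \cite{fe}. For analytic metrics, the intersections produce a function on an open set of unit vectors that is invariant under parallel transport (Section \ref{sec:C}). As in \cite{ba}, the Berger--Simons theorem then finishes the proof.

The examples in Section \ref{sec:A} are elementary, and their construction does not use the distributions. They are warped products in the sense of Bishop and O'Neill \cite{bion}. The smallest is $\mathbb H^2\times\R^3$, with the three Euclidean coordinates warped over three disjoint half-planes. Together the three warpings make the holonomy irreducible, but no geodesic visits more than two of them.

\section{Notation and Preliminaries}\label{prelim}

In this section $M$ is a smooth Hadamard $d$-manifold with curvature tensor $R$ and unit sphere bundle $SM$. The geodesic with initial velocity $v$ is $\gamma_v$. A \textit{line} is a complete geodesic. A subspace of $T_pM$ that is tangent to a flat is often identified with that flat.

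\subsection{Jacobi operators and kernel distributions.}
For $v\in T_pM$, the Jacobi operator $\J_v(w)=R(w,v)v$ is a negative semidefinite endomorphism of $T_pM$. Let $E_v$ be its kernel. For $v\neq0$, let $D_v\subset E_v$ consist of the initial values of parallel Jacobi fields along $\gamma_v$, so that $\rk(v)=\dim D_v$. The \textit{corank} of a geodesic or of a geodesic segment is $d$ minus the dimension of the space of parallel Jacobi fields along it.

The \textit{nullity space} at $p$ is $Z_p=\{w\in T_pM : R(w,\cdot)=0\}$, and its codimension is the \textit{conullity} of $p$. It lies in every $E_v$. The conullity is never one. If it is two and $v\notin Z_p$, then $E_v$ is the hyperplane $Z_p+\R v$.

\begin{lemma}\label{dual}
Let $v,w\in T_pM$.
\begin{enumerate}
\item $w\in E_v$ if and only if $R(w,v,v,w)=0$, if and only if $v\in E_w$.
\item $w\in Z_p$ if and only if $\J_w=0$.
\end{enumerate}
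\end{lemma}

\begin{proof}
A semidefinite form vanishes on a vector only if the vector is in its kernel. This gives (1). If $\J_w=0$, then $R(w,x)x=0$ for all $x$ by (1). So $R(w,x,y,z)$ is alternating in $x,y,z$, and it vanishes by the first Bianchi identity. The converse is clear.
\end{proof}

By (1), a great circle of $S_pM$ that is tangent to the distribution $v\mapsto E_v\cap v^\perp$ at one point is tangent to it at all points. This is the totally geodesic property of \cite{sss}. The next lemma is a version of the Hangan--Lutz theorem \cite{halu} that allows singular distributions. It has a short proof because our distribution comes from a curvature tensor.

\begin{lemma}\label{skew}
Suppose that $R\neq0$ at $p$ and that all Jacobi operators at $p$ have rank at most one. Then there is a skew-symmetric map $A$ of $T_pM$ with $\J_v(w)=-\langle Av,w\rangle Av$. Moreover $Z_p=\ker A$, and each subspace on which the sectional curvatures vanish is isotropic for $\langle A\cdot,\cdot\rangle$.
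\end{lemma}

\begin{proof}
The symmetric matrix $-\J_v$ has rank one over the field of rational functions of $v$, and its entries are quadratic forms. By unique factorization, $-\J_v=h(v)\,a(v)a(v)^t$, where $h$ is a homogeneous polynomial and $a$ is a vector of coprime homogeneous polynomials. Since $\J_v(v)=0$, we have $\langle a(v),v\rangle=0$, so $a$ is not constant. Hence $a$ is linear and skew-symmetric, and $h$ is a positive constant. Take $Av=\sqrt h\,a(v)$. The remaining claims follow from Lemma \ref{dual}.
\end{proof}

\subsection{Convex sets and parallel sets.}
Two flats are \textit{parallel} if they are at finite Hausdorff distance. For a flat $W$ of positive dimension, $P(W)$ denotes the union of all flats parallel to $W$. We use the following standard facts; see \cite{bgs}, \cite[Chapters II.2 and II.8]{brha}, and \cite{heim}.

\begin{enumerate}
\item[(C1)] A closed convex set $K$ is the closure of its relative interior $K^\circ$, which is a totally geodesic submanifold. If $x\in K^\circ$ and $y\in K$, then $[x,y)\subset K^\circ$. Hence a flat in $K$ lies either in $K^\circ$ or in $\partial K=K\setminus K^\circ$.
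\item[(C2)] $P(W)$ is closed, convex, and isometric to a product $W\times C$. It contains every flat that contains a parallel of $W$. If $P(W)=M$, then $W$ is a Riemannian factor of $M$.
\item[(C3)] Suppose that a closed convex set $K$ contains a line $\ell$. Then $K$ contains each line parallel to $\ell$ that it meets. The nearest point projection onto $K$ maps lines parallel to $\ell$ onto lines parallel to $\ell$.
\item[(C4)] For a line $\ell$, the sum of its two Busemann functions,
\[
\beta_\ell(y)=\lim_{s\to\infty}\big(\dist(y,\ell(s))+\dist(y,\ell(-s))-2s\big),
\]
is a nonnegative convex $C^2$ function with zero set $P(\ell)$. If $\gamma_v$ is parallel to $\ell$, then the kernel of $\Hess\beta_\ell$ at $\gamma_v(0)$ is $D_v$.
\end{enumerate}

For the last assertion, recall that the Hessians of the two Busemann functions are nonnegative and are given by the stable and unstable Jacobi fields. A Jacobi field that is both stable and unstable is bounded, and therefore parallel.

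\subsection{Regular vectors and flats.}\label{sec:flats}
For $v\in S_pM$ and $T>0$, define a nonnegative quadratic form on $T_pM$ by
\[
q^T_v(w)=-\int_{-T}^T\langle \J_{\dot\gamma_v(t)}w(t),w(t)\rangle\,dt,
\]
where $w(t)$ is the parallel field with $w(0)=w$. Its kernel contains $D_v$, with equality for large $T$. So the rank is upper semicontinuous on $SM$. A vector is \textit{regular} if its rank equals the rank of $M$. Regular vectors form a nonempty open set.

The next two lemmas adapt results of Ballmann, Brin, and Eberlein \cite{bbe}. We give proofs, since neither recurrence nor density of regular vectors is available here.

\begin{lemma}\label{strip}
Suppose that the rank is constant near $v\in S_pM$. Then $u\mapsto D_u$ is smooth near $v$. The point $p$ lies in the relative interior of $P(\gamma_v)$, the tangent space of $P(\gamma_v)$ at $p$ is $D_v$, and all planes in $D_v$ have curvature zero.
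\end{lemma}

\begin{proof}
Let $m=\rk(v)$ and choose $T$ with $\ker q_v^T=D_v$. For $u$ near $v$, the kernel of $q^T_u$ has dimension at most $m$ and contains $D_u$. Hence $D_u=\ker q_u^T$, and this subspace varies smoothly.

Let $u(s)$ start at $v$ and be parallel along a curve $c(s)$ with $\dot c(s)\in D_{u(s)}$. The variation fields of the geodesics $\gamma_{u(s)}$ are parallel, so these geodesics stay at bounded distance from $\gamma_v$. Thus $c$ lies in $P(\gamma_v)$. Composing the flows of $m$ vector fields that span the horizontal lift of $D$, we find that $P(\gamma_v)$ contains an $m$-dimensional submanifold through $p$. On the other hand, flat strips give parallel Jacobi fields, so $P(\gamma_v)\subset\exp_p(D_v)$. This proves the claims about $P(\gamma_v)$.

Now let $u\in D_v$ be close to $v$. The segment $\gamma_u([-T,T])$ lies in the totally geodesic submanifold $P(\gamma_v)^\circ$. So $D_v$ and $D_v^\perp$ are orthogonal for $q_u^T$. This form is definite on $D_v^\perp$ by continuity. Hence $D_u\subset D_v$, and equality holds by dimension. Therefore $\J_u$ vanishes on $D_v$ for all $u$ in an open subset of $D_v$, and so for all $u\in D_v$.
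\end{proof}

\begin{lemma}\label{flat}
If $v\in S_pM$ is regular, then $P(\gamma_v)$ is a flat tangent to $D_v$.
\end{lemma}

\begin{proof}
Let $k=\rk(v)$ and $P=P(\gamma_v)$. It suffices to show that every line parallel to $\gamma_v$ is regular. Lemma \ref{strip} then shows that $P$ has no boundary and no curvature.

Let $c:[0,1]\to P$ be a geodesic with $c(0)=p$, and let $v(t)$ be the direction of the parallel to $\gamma_v$ through $c(t)$. The tangent spaces of $P^\circ$ along $c([0,1))$ extend to a parallel field $L(t)$ of $k$-dimensional subspaces on $[0,1]$. This field is invariant under $\J_{\dot c}$.

Suppose that $\rk(v(1))>k$, and choose $0\neq y\in D_{v(1)}\cap L(1)^\perp$. Let $c_s:[0,1]\to M$ be the geodesic from $p$ to $\exp(sy)$. Its variation field $\xi$ at $s=0$ is orthogonal to $L$ and is nonzero for $t>0$. Put $\beta=\beta_{\gamma_v}$. By (C4),
\[
0\leq\beta(c_s(t))\leq t\,\beta(\exp(sy))=o(s^2).
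\]
So $\xi(t)$ lies in the kernel $D_{v(t)}$ of $\Hess\beta$. But for small $t$ the vector $v(t)$ is regular, and $D_{v(t)}=L(t)$ by Lemma \ref{strip}. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

Fix $d$ and $k$ with $2\leq k\leq d-3$. Let $H_0,\dots,H_k$ be closed half-planes in the hyperbolic plane $X$ that are pairwise at positive distance. Let $s_i$ be the signed distance to $\partial H_i$, positive inside $H_i$. Define a smooth function $\varphi$ by
\[
\varphi(s)=1\quad(s\leq0),\qquad \varphi(s)=1+\int_0^s(s-t)e^{-1/t}\,dt\quad(s>0),
\]
and put $f_i=\varphi\circ s_i$. Then $f_i=1$ outside $H_i$, and
\[
\Hess f_i=\varphi''(s_i)\,ds_i^2+\varphi'(s_i)\tanh(s_i)\,(g_X-ds_i^2).
\]
This form is positive definite in the interior of $H_i$ and zero elsewhere.

Write the coordinates of $\R^{d-2}$ as $(y_0,\dots,y_k)$, where $y_0\in\R^{d-k-2}$ and $y_1,\dots,y_k\in\R$. Throughout this section $M=X\times\R^{d-2}$ carries the metric
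\begin{equation}\label{metric}
g=g_X+\sum_{i=0}^kf_i^2\,|dy_i|^2 .
\end{equation}

\begin{lemma}\label{hadamard}
$M$ is a Hadamard manifold of bounded curvature.
\end{lemma}

\begin{proof}
The metric dominates the product metric, so it is complete. Near any point at most one $f_i$ is nonconstant. So $M$ is locally the product of a Euclidean space and a warped product $X\times_{f_i}\R^m$. The base of this warped product is negatively curved, its fiber is flat, and its warping function is convex. Hence $\sec\leq0$ by \cite{bion}. The curvature tensor is determined by the curvature of $X$, by $f_i^{-1}\Hess f_i$, and by $f_i^{-2}|\nabla f_i|^2$. All three are bounded.
\end{proof}

Let $U_i=\operatorname{int}(H_i)\times\R^{d-2}$.

\begin{lemma}\label{visit}
A geodesic of $M$ meets at most two of the sets $U_i$.
\end{lemma}

\begin{proof}
Outside the sets $U_i$ the metric is the product metric. So $\partial U_i$ is a complete totally geodesic hypersurface, and a geodesic that meets it twice lies in it. A geodesic that meets $U_i$ therefore contains a ray lying in $U_i$. The sets $U_i$ are disjoint, and a geodesic has two ends.
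\end{proof}

\begin{lemma}\label{rankk}
Every geodesic of $M$ lies in a $k$-flat, and $M$ has rank $k$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a line, and let $I$ be the set of indices $i$ for which $\gamma$ misses $U_i$. By Lemma \ref{visit}, $|I|\geq k-1$. On the set $M_I=M\setminus\bigcup_{i\in I}U_i$ we have $f_i=1$ for all $i\in I$. So $M_I$ is a Riemannian product $M_I'\times\R^m$, where $\R^m$ has the coordinates $y_i$, $i\in I$. Write $\gamma=(\gamma',\gamma'')$ accordingly.

If $\gamma'$ is nonconstant, then $\gamma'\times\R^m$ is a flat of dimension $m+1\geq k$ containing $\gamma$. If $\gamma'$ is constant, then $\gamma$ projects to a point of $X$, so $|I|\geq k$. In that case $\{\gamma'\}\times\R^m$ is a flat of dimension at least $k$ containing $\gamma$.

It remains to find a geodesic of rank $k$. The surface $X\times\{0\}$ is totally geodesic. For each scalar coordinate $y$ in the block $y_i$, the unit field $e_y=f_i^{-1}\partial_y$ is parallel along this surface. Let $\sigma\subset X\times\{0\}$ be the line perpendicular to both $\partial H_0$ and $\partial H_1$. The fields $e_y$ and the unit normal of $\sigma$ in $X$ diagonalize $\J_{\dot\sigma}$. The eigenvalue of the unit normal is $-1$, and that of $e_y$ is $-f_i^{-1}\Hess f_i(\dot\sigma,\dot\sigma)$. For $i=0$ and $i=1$ the latter is somewhere negative. So every parallel Jacobi field along $\sigma$ is a combination of the $k$ fields $\dot\sigma,e_{y_2},\dots,e_{y_k}$.
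\end{proof}

\noindent\textit{Proof of Theorem \ref{thm:A}}:
By Lemmas \ref{hadamard} and \ref{rankk}, it remains to compute the holonomy and to exclude symmetry. At a point of $\operatorname{int}(H_i)\times\{0\}$, let $u$ be tangent to $X$ and let $y$ be a coordinate in the block $y_i$. The warped product formulas give
\[
R(u,e_y)=\pm f_i^{-1}(\nabla_u\nabla f_i)\wedge e_y .
\]
Here $\Hess f_i$ is nondegenerate. Transport these endomorphisms within $X\times\{0\}$ to a base point $o$. The holonomy algebra is then seen to contain $u\wedge e_y$ for all $u\in T_oX$ and all $d-2$ coordinates $y$. These elements generate $\mathfrak{so}(d)$. In particular $M$ is irreducible.

An irreducible symmetric space is Einstein. An open subset of $M$ is isometric to an open subset of $X\times\R^{d-2}$, so $M$ is not symmetric.
\hfill$\Box$

\begin{remark}
The Tits boundary of $M$ has diameter $\pi$. Indeed, two rays from a point outside all the $U_i$ together meet at most two of these sets. So both rays lie in a convex set $M_I$ that splits off a line, and their endpoints are at Tits distance at most $\pi$. Thus Tits diameter $\pi$ does not by itself force a Hadamard manifold to be reducible or symmetric.
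\end{remark}

\section{Proof of Theorem \ref{thm:B}}

Throughout this section $M$ is a nonflat Hadamard manifold of dimension $d\geq5$ and rank at least $d-2$. Every Jacobi operator then has rank at most two. A geodesic of corank two is regular, and by Lemma \ref{flat} it lies in a $(d-2)$-flat.

\subsection{Points of conullity at least three.}\label{sec:three}

\begin{proposition}\label{three}
If some point has conullity at least three, then $M$ has rank $d-2$ and splits off $\R^{d-4}$.
\end{proposition}

\begin{proof}
\textbf{Case I:} \textit{some Jacobi operator, at a point $p$, has rank two.}

The vectors $v\in S_pM$ for which $\J_v$ has rank two form an open dense set $\mathcal V$. For $v\in\mathcal V$, the space $D_v=E_v$ is tangent to a $(d-2)$-flat. It suffices to find a $(d-4)$-dimensional subspace $W$ lying in $E_v$ for all $v\in\mathcal V$. For then $P(W)$ contains a dense subset of $M$, and (C2) applies.

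Suppose that $E_v+E_{v'}=T_pM$ for some $v,v'\in\mathcal V$, and put $W=E_v\cap E_{v'}$. A vector $w\in W$ makes curvature zero with all vectors in $E_v\cup E_{v'}$. By Lemma \ref{dual}, $\J_w=0$ and $w\in Z_p$. So $W$ is as required.

Otherwise, any two of the $2$-planes $E_v^\perp$, $v\in\mathcal V$, meet in at least a line. Planes with this property either share a line or lie in a common $3$-space. They cannot share a line, since $\mathcal V$ would then lie in a hyperplane. The orthogonal complement of the $3$-space lies in every $E_v$, and we take $W$ inside it.

\textbf{Case II:} \textit{all Jacobi operators of $M$ have rank at most one.}

Let $O$ be the open set of points with conullity at least three. At each point of $O$, the skew-symmetric map $A$ of Lemma \ref{skew} has rank at least four.

We claim that the vectors of corank two are dense in the unit sphere bundle of $O$. If not, there is an open set of vectors $v$ over $O$ with $Av\neq0$ and corank at most one. On this set $D_v=E_v=(Av)^\perp$. By Lemma \ref{strip}, this hyperplane is isotropic for $\langle A\cdot,\cdot\rangle$. That forces $\rk A\leq2$, a contradiction.

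Fix $p\in O$. Limits of flats are flats, so by the claim every $v\in S_pM$ is tangent to a $(d-2)$-flat. The tangent space of such a flat is isotropic and has codimension two. Hence $\rk A=4$, and this tangent space is a maximal isotropic subspace. It therefore contains $W=\ker A$, which has dimension $d-4$. So $P(W)=M$.
\end{proof}

\subsection{Manifolds of conullity two.}\label{sec:two}
In this subsection we assume that all points have conullity at most two. Let $\mathcal O$ be the open set where $R\neq0$. On $\mathcal O$ the nullity spaces have their least dimension, $d-2$. By the completeness theorem for nullity foliations \cite{ma}, they are tangent to a foliation of $\mathcal O$ by complete, flat, totally geodesic leaves. Thus each $x\in\mathcal O$ lies in a $(d-2)$-flat $\Lambda_x\subset\mathcal O$ tangent to $Z_x$. Two such flats are equal or disjoint.

\begin{lemma}\label{see}
Let $x\in\mathcal O$, let $\ell$ be a line in $\Lambda_x$, and let $y\in M$. If each segment from $y$ to a point of $\ell$ has corank at most one, then $y\in P(\ell)$.
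\end{lemma}

\begin{proof}
We may assume that $y\notin\Lambda_x$. Let $\sigma:[0,1]\to M$ be the segment from $y$ to $\ell(s)$. It is not tangent to $\Lambda_x$, so $E_{\dot\sigma(1)}$ is a hyperplane, and this hyperplane contains $\dot\ell(s)$. Since $\sigma$ has corank at most one, each vector of the hyperplane is the terminal value of a parallel Jacobi field.

Let $Y$ be the parallel Jacobi field with $Y(1)=\dot\ell(s)$. Then $tY(t)$ is the variation field of the segments from $y$ to $\ell$. The second variation formula gives $\frac{d^2}{ds^2}\dist(y,\ell(s))^2=2$. Hence $\dist(y,\ell(s))^2=s^2+as+b$ for constants $a$ and $b$. It follows that $\beta_\ell(y)=\frac a2-\frac a2=0$.
\end{proof}

\begin{proposition}\label{one}
If $M$ has rank at least $d-1$, then it splits off $\R^{d-2}$.
\end{proposition}

\begin{proof}
Fix $x\in\mathcal O$. By Lemma \ref{see}, $P(\ell)=M$ for every line $\ell$ in $\Lambda_x$. So each vector in $Z_x$ extends to a parallel vector field on $M$.
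\end{proof}

\begin{lemma}\label{interior}
If $M$ has rank $d-2$, then there is a $(d-3)$-flat $W$ such that $P(W)$ has nonempty interior in $M$. This interior contains a segment of corank two with endpoints in $\mathcal O$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a line of corank two, and let $F$ be the $(d-2)$-flat $P(\gamma)$. Each kernel $E_{\dot\gamma(t)}$ has codimension at most one. So there are points $x_1,x_2$ on $\gamma$ whose kernels $E_1,E_2$ are hyperplanes that are not parallel translates of each other along $\gamma$. Then $x_i\in\mathcal O$, the line $\gamma$ is not tangent to $\Lambda_{x_i}$, and
\[
T_{x_i}F\subset E_i=Z_{x_i}+\R\dot\gamma .
\]
Hence $F\cap\Lambda_{x_i}$ is a hyperplane in $F$. The leaves $\Lambda_{x_1}$ and $\Lambda_{x_2}$ are distinct, since otherwise they would contain $\gamma$. So these two hyperplanes of $F$ are disjoint, and therefore parallel. Let $W$ be one of them. By (C2), the set $K=P(W)$ contains $F$, $\Lambda_{x_1}$, and $\Lambda_{x_2}$.

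Suppose that $\dim K<d$. Choose segments in $K^\circ$ converging to $[x_1,x_2]$, and choose parallel unit fields along them that are normal to $K^\circ$. A subsequence converges to a parallel unit field along $[x_1,x_2]$. At $x_i$ this field is orthogonal to all directions pointing into $K$, and hence to $E_i$. So $E_1$ and $E_2$ are parallel translates, a contradiction.

Thus $K^\circ$ is open in $M$ and dense in $K$. Segments near $[x_1,x_2]$ have corank two and endpoints in $\mathcal O$, and some of them lie in $K^\circ$.
\end{proof}

\begin{proposition}\label{two}
If $M$ has rank $d-2$, then it splits off $\R^{d-3}$.
\end{proposition}

\begin{proof}
Let $W$ be as in Lemma \ref{interior}, and write $K=P(W)=W\times C$, where $\dim C=3$. We identify $C$ with one of its slices in $K$. Assume that $K\neq M$, so that $\partial C\neq\emptyset$. We derive a contradiction in three steps.

\textit{Step 1: $C^\circ$ contains two nonparallel lines that lie in nullity leaves.}
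Let $[x_1,x_2]\subset K^\circ$ be the segment given by Lemma \ref{interior}. On $K^\circ$ the directions of $W$ are spanned by parallel vector fields, so they lie in the nullity. Hence $\Lambda_{x_i}$ contains a parallel of $W$. By (C1) and (C2), $\Lambda_{x_i}=W\times\ell_i$ for a line $\ell_i\subset C^\circ$.

If $\ell_1$ and $\ell_2$ were parallel, then $[x_1,x_2]$ would lie in a nullity leaf or in a flat strip of dimension $d-1$. Its corank would then be at most one. So they are not parallel.

\textit{Step 2: $\partial C\subset P(\ell_1)\cap P(\ell_2)$.}
Let $b\in\partial C$ and $x\in C^\circ$, and suppose that $[x,b]$ has corank two. The line extending this segment is regular, and it has the same parallel Jacobi fields as the segment. These include the fields tangent to $W$. So the $(d-2)$-flat containing this line contains a parallel of $W$, and it lies in $K$. It meets both $K^\circ$ and $\partial K$, contrary to (C1).

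Hence all segments from $b$ to $C^\circ$ have corank at most one, and Lemma \ref{see} gives the claim.

\textit{Step 3: the curvature vanishes at a point of $\ell_1$ or $\ell_2$.}
Let $Q=C\cap P(\ell_1)\cap P(\ell_2)$, a closed convex set, and fix $b\in\partial C$. The line through $b$ parallel to $\ell_i$ lies in $C$ by (C3), in $\partial C$ by (C1), and in $Q$ by Step 2. By (C3) again, $Q$ is a union of lines parallel to $\ell_1$, and it is also a union of lines parallel to $\ell_2$.

The first family splits $Q$ as $\R\times Q_1$. The second projects to a family of parallel lines covering $Q_1$. Therefore $Q=\R^2\times Q_2$, and the planes $\R^2\times\{\mathrm{pt}\}$ contain both families. Let $\Pi$ be the plane through $b$. By (C1), $\Pi\subset\partial C$.

By (C3), the nearest point projections of $\ell_1$ and $\ell_2$ to $\Pi$ are nonparallel lines. They meet at a point $o$. Let $z_i\in\ell_i$ be the point that projects to $o$. Since $z_i\in C^\circ$, we have $z_i\notin\Pi$. Both segments $[o,z_i]$ are normal to the flat hypersurface $W\times\Pi$ of $M$. They cannot leave $o$ in opposite directions, since $o$ would then lie in $[z_1,z_2]\subset C^\circ$. After relabeling, we may assume that $z_1\in[o,z_2]$.

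The convex set $P(\ell_2)$ contains $o$ and $z_2$, and so it contains $z_1$. Thus $z_1\in Q\setminus\Pi$. The plane $\Pi$ and its parallel through $z_1$ bound a flat three-dimensional slab in $Q$. The product of this slab with $W$ is a flat $d$-dimensional region containing $z_1$. Hence $R=0$ at $z_1$. This is impossible, because $z_1\in\Lambda_{x_1}\subset\mathcal O$.
\end{proof}

\noindent\textit{Proof of Theorem \ref{thm:B}}:
The flat case is trivial. If some point has conullity at least three, use Proposition \ref{three}; this case does not occur in rank at least $d-1$. Otherwise use Propositions \ref{one} and \ref{two}.
\hfill$\Box$

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

Throughout this section $M$ is real-analytic of rank $k$, with $r=d-k\geq1$ and $k>\rho(r)$. Let $\mathcal U\subset SM$ be the set of regular vectors. In an analytic manifold every flat strip extends to a flat plane. So parallel sets are complete totally geodesic submanifolds without boundary \cite{bgs}.

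\subsection{Intersections of leaves.}

\begin{lemma}\label{adams}
Each $v\in\mathcal U$ is tangent to a complete totally geodesic submanifold of dimension greater than $k$ that has a nontrivial Euclidean de Rham factor.
\end{lemma}

\begin{proof}
Let $v\in S_pM$, and let $N=D_v^\perp$, a space of dimension $r$. For small $x\in N$ the direction of $v+x$ is regular. The space $D_{v+x}$ is then the graph of a linear map $B(x):D_v\to N$ that depends continuously on $x$. Since $v+x\in D_{v+x}$, we have $B(x)v=x$.

Suppose that $B(x)$ is injective for all $x$ in a small sphere $S^{r-1}\subset N$ about the origin. Complete $v$ to a basis $v,w_2,\dots,w_k$ of $D_v$. The vectors $x,B(x)w_2,\dots,B(x)w_k$ are linearly independent. Projecting them to $x^\perp$ gives $k-1$ pointwise independent vector fields on $S^{r-1}$. By Adams' theorem \cite{ad}, there are at most $\rho(r)-1$ such fields. This contradicts $k>\rho(r)$.

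So for some $x\neq0$, the distinct spaces $D_v$ and $D_{v+x}$ share a unit vector $w$. Both are tangent to $k$-flats by Lemma \ref{flat}. The parallel set $P(\gamma_w)$ contains both flats and splits off $\gamma_w$.
\end{proof}

\begin{lemma}\label{family}
There are a nonempty open set $\mathcal U_0\subset\mathcal U$ and subspaces $0\neq W_v\subset L_v$ of the tangent space at the footpoint of $v$, depending smoothly on $v\in\mathcal U_0$, with the following properties.
\begin{enumerate}
\item $v\in L_v$ and $\dim L_v>k$.
\item $K_v=\exp(L_v)$ is totally geodesic.
\item $W_v$ is the tangent space of the Euclidean de Rham factor of $K_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m>k$ and $j\geq1$, consider the bundle over $\mathcal U$ of triples $(v,L,W)$ with $v\in L$, $W\subset L$, $\dim L=m$, and $\dim W=j$. Its fibers are compact. Let $\mathcal A_{m,j}$ be the set of triples for which $\exp(L)$ is totally geodesic and $W$ is contained in its Euclidean factor.

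By Cartan's criterion, the first condition says that the parallel translates of $L$ along the geodesics $\gamma_x$, $x\in L$, are invariant under $R$. Given the first, the second says that $R(y,z)$ annihilates the translate of $W$ whenever $y$ and $z$ lie in the translate of $L$. So $\mathcal A_{m,j}$ is locally the common zero set of a family of analytic functions. It is therefore closed, and it is a countable union of submanifolds.

The projections of the finitely many sets $\mathcal A_{m,j}$ are closed in $\mathcal U$. They cover $\mathcal U$ by Lemma \ref{adams}, so one of them has nonempty interior. Choose such a set with $j$ maximal, and remove from the interior of its projection the nowhere dense projections with larger $j$. By Sard's theorem, some submanifold in $\mathcal A_{m,j}$ projects submersively at a point over the remaining open set. A local section through that point gives $L_v$ and $W_v$. Property (3) holds because the projections with larger $j$ were removed.
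\end{proof}

\subsection{A function invariant under parallel transport.}

\begin{lemma}\label{frame}
Let $v(s)$ be a smooth curve in $\mathcal U_0$. For small $s$ there is a smooth orthonormal basis $\{w_i(s)\}$ of $W_{v(s)}$ with $\nabla_sw_i\perp L_{v(s)}$.
\end{lemma}

\begin{proof}
Let $c(s)$ be the footpoint of $v(s)$, and put $K_s=K_{v(s)}$. These submanifolds form a smooth family. After reparametrizing by a time-dependent flow, we obtain embeddings $\phi_s$ of a neighborhood of $c(0)$ in $K_0$ into $K_s$ such that $\phi_0$ is the inclusion and $\partial_s\phi_s$ is normal to $K_s$.

Each $K_s$ is totally geodesic, so $\frac{d}{ds}\phi_s^*g=0$, and $\phi_s$ is a local isometry. On a simply connected analytic manifold, local parallel vector fields extend globally. Hence $d\phi_s$ maps the Euclidean factor of $K_0$ onto that of $K_s$.

Write $c(s)=\phi_s(b(s))$. Let $\{e_i\}$ be orthonormal parallel fields on $K_0$ that span its Euclidean factor, and put $w_i(s)=d\phi_s(e_i(b(s)))$. Since $e_i$ is parallel and $K_s$ is totally geodesic, $\nabla_sw_i=\nabla_{w_i}(\partial_s\phi_s)$. This is the tangential derivative of a normal field along $K_s$, so it is normal to $K_s$.
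\end{proof}

\noindent\textit{Proof of Theorem \ref{thm:C}}:
Let $\pi_v$ be the orthogonal projection onto $W_v$, and define $\Phi:\mathcal U_0\to\R$ by $\Phi(v)=\|\pi_vv\|^2$. Let $v(s)$ be a curve in $\mathcal U_0$, with $w_i(s)$ as in Lemma \ref{frame}. Since $v(s)\in L_{v(s)}$,
\begin{equation}\label{deriv}
\frac{d}{ds}\langle v,w_i\rangle=\langle\nabla_sv,w_i\rangle,\qquad\text{and hence}\qquad \frac{d}{ds}\Phi(v)=2\langle\pi_vv,\nabla_sv\rangle .
\end{equation}
In particular, $\Phi$ is annihilated by all horizontal vector fields on $\mathcal U_0$, and therefore by their iterated brackets.

We claim that $d\Phi\neq0$ somewhere. First, some $v\in\mathcal U_0$ has $\pi_vv\neq0$. Indeed, if $\pi_vv=0$, then rotating $v$ toward $w_1$ within its tangent sphere makes $\langle v,w_1\rangle$ nonzero, by (\ref{deriv}). Second, $v\notin W_v$. Otherwise $K_v\subset P(\gamma_v)$, whereas $\dim K_v>k=\dim P(\gamma_v)$. So at some $v$ the vector $\pi_vv$ is not a multiple of $v$. By (\ref{deriv}), $\Phi$ has a nonzero vertical derivative there.

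In an analytic manifold, the holonomy algebra at a point is spanned by the curvature tensor and its covariant derivatives at that point \cite[Sections II.10 and III.9]{kono}. Suppose that the holonomy group were transitive on the unit sphere. Then the horizontal fields and their iterated brackets would span every tangent space of $SM$, and $d\Phi$ would vanish identically. So the holonomy group is not transitive. By the theorems of de Rham and Berger--Simons \cite{si}, $M$ is reducible or symmetric.
\hfill$\Box$

\end{document}
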